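\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{question}[lemma]{Question}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\st}{\mathrm{st}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}

\title[Knotted lines in positive characteristic]{Knotted lines in affine three-space in positive characteristic: an \'etale torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

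\begin{abstract}
We prove that over an algebraically closed field of characteristic $p>0$ and transcendence degree at least six, the affine line has infinitely many inequivalent closed embeddings into affine three-space. This settles Abhyankar's embedding problem for these fields. The generic polynomial curve of degree six is already non-rectifiable, and all our examples remain so after taking the product with an affine space. The obstruction is a Reidemeister torsion with values in Galois cohomology, which we compute from the double points of a plane projection.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Two closed subvarieties of the affine space $\A^N$ are \emph{equivalent} if a polynomial automorphism of $\A^N$ takes one to the other, and a subvariety is \emph{rectifiable} if it is equivalent to a linear subspace. The embedding problem \cite{Kraft} asks whether every closed subvariety isomorphic to an affine space is rectifiable. For \emph{lines}, that is, closed subvarieties isomorphic to $\A^1$, this is the algebraic counterpart of classical knot theory.

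Lines in the plane are rectifiable in characteristic zero \cite{AM,Suzuki}, but need not be in positive characteristic \cite{Segre,Nagata}. Lines in $\A^N$ with $N\geq4$ are rectifiable over every infinite field \cite{Srinivas}; see also \cite{Kaliman}. For the remaining dimension, Abhyankar \cite{Abhyankar} conjectured in 1977 that $\A^3$ contains non-rectifiable lines. Several of the proposed candidates were later rectified \cite{Craighero,BR,Lewis}. Over $\mathbb{R}$ there are examples due to Shastri \cite{Shastri}, detected by the knot type of their real points. Motivic approaches are developed in \cite{WW,FD}, and Fedorov \cite{Fedorov} has recently used higher Chow groups to find inequivalent embeddings in $\A^3_{\mathbb{C}}$ of every smooth \emph{non-rational} affine curve. We know of no non-rectifiable line in $\A^3$ in the literature over an algebraically closed field, or over any field of positive characteristic.

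We state our results on lines in Section~\ref{intro:lines}, and describe the invariant behind them in Section~\ref{intro:torsion}.

\subsection{Lines}\label{intro:lines}

\begin{mainthm}\label{thm:main}
Let $\Bbbk$ be an algebraically closed field of characteristic $p>0$, of transcendence degree at least $6$ over $\F_p$. There are lines $C_1,C_2,\dots\subset\A^3_\Bbbk$ such that for every $r\geq0$ the subvarieties $C_m\times\A^r\subset\A^{r+3}$ are pairwise inequivalent, and none of them lies on a hypersurface isomorphic to $\A^{r+2}$. In particular, none of them is rectifiable.
\end{mainthm}

Together with the results quoted above, this gives the following.

\begin{cor}
Over such a field, all lines in $\A^N$ are rectifiable if and only if $N\notin\{2,3\}$. Moreover, the embedding problem has a negative answer in codimension two for every $N\geq3$.
\end{cor}

Examples occur in small degree.

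\begin{mainthm}\label{thm:generic}
Let $d\geq6$ and let $x,y,z$ be polynomials in $t$ of degree $d$, whose $3d+3$ coefficients are algebraically independent over $\F_p$. Then $(x,y,z)\colon\A^1\to\A^3$ is a closed embedding. Over no extension field does its image lie on a closed surface isomorphic to $\A^2$; in particular, it never becomes rectifiable.
\end{mainthm}

\subsection{The torsion}\label{intro:torsion}

From now on all fields contain $\F=\overline{\F}_p$. Fix a prime $\ell\geq5$ different from $p$, put $\Lambda=\mathbb{Z}/\ell$, and choose a primitive $\ell$-th root of unity in $\F$ so that Tate twists can be omitted. We write $H^*(X)$ for \'etale cohomology with coefficients in $\Lambda$, and $(u)\in H^1(X)$ for the Kummer class of a unit $u$. Juxtaposition denotes the cup product.

\begin{mainthm}\label{thm:torsion}
To every field $K$ and every closed subvariety $C\subset\A^N_K$ isomorphic to $\A^{N-2}_K$ one can assign a class $\theta_\ell(C)\in H^6(K)$ such that
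\begin{enumerate}
\item[(I)] $\theta_\ell$ is invariant under equivalence and commutes with field extensions;
\item[(II)] $\theta_\ell(C\times\A^1)=\theta_\ell(C)$;
\item[(III)] $\theta_\ell(C)=0$ if $C$ lies on a hypersurface isomorphic to $\A^{N-1}_K$.
\end{enumerate}
\end{mainthm}

We compute $\theta_\ell$ from a projection. A \emph{diagram} over a field $K_0$ is an unramified map $\nu=(x,y)\colon\A^1\to\A^2$ which is injective on geometric points, except for finitely many transverse double points
\[
P_i=\nu(s_i)=\nu(t_i),\qquad s_i,t_i\in K_0,\quad 1\leq i\leq n.
\]
A pair of double points determines the cross-ratio
\[
c_{ij}=c_{ji}=\frac{(s_j-s_i)(t_j-t_i)}{(s_j-t_i)(t_j-s_i)}\in K_0^\times,\qquad i\neq j.
\]
Given a field $K\supset K_0$ and $z\in K[t]$, we label $P_i$ by its \emph{height} $\eta_i=z(t_i)-z(s_i)$. The map $(x,y,z)$ is finite and unramified, so it is a closed embedding exactly when all heights are nonzero. By interpolation, every $n$-tuple of heights occurs. For $I=\{i_1<\dots<i_r\}$ write $(\eta_I)=(\eta_{i_1})\cdots(\eta_{i_r})$.

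\begin{mainthm}\label{thm:formula}
For a diagram over $K_0$ there are classes $a_I\in H^{6-|I|}(K_0)$, indexed by the subsets $I\subset\{1,\dots,n\}$ with $|I|\leq3$, such that every line $C=(x,y,z)(\A^1)\subset\A^3_K$ over this diagram satisfies
\[
\theta_\ell(C)=\sum_{|I|\leq3}(\eta_I)\,a_I .
\]
The leading coefficients are $a_{\{i,j,k\}}=\pm2\,(c_{ij})(c_{jk})(c_{ki})$.
\end{mainthm}

Thus $\theta_\ell$ behaves like a Vassiliev invariant of type three. Taking the residue along $\eta_i=0$, where the curve acquires a double point, plays the role of a crossing change.

\begin{remark}
The definition of $\theta_\ell$ follows that of Reidemeister torsion \cite{Milnor}, with strata in place of cells and with a twisting class of degree three. In the smooth setting such twisted torsions were studied by Mathai and Wu \cite{MW}; for torsion defined by determinants over derived rings see \cite{NS}. Obstructing isotopies by double points carrying labels is the method of Dax \cite{Dax}. Our leading term is an analogue of the weight system of the Alexander polynomial \cite{BG} and of the wheel classes of spaces of long embeddings \cite{SW}. Transcendental parameters are used as in Mumford's work on zero-cycles \cite{Mumford}. No result of these papers is needed below.
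\end{remark}

\begin{remark}
The proofs use no compactification, so they need neither resolution of singularities nor control of wild ramification at infinity. They also apply in characteristic zero, with $\F=\overline{\mathbb{Q}}$. Some hypothesis on the transcendence degree is essential to the method; see Section~\ref{sec:open}.
\end{remark}

\subsection*{Outline}
In Section~\ref{sec:applications} we deduce Theorems~\ref{thm:main} and~\ref{thm:generic} from Theorems~\ref{thm:torsion} and~\ref{thm:formula}. In Section~\ref{sec:torsion} we define the torsion and prove Theorem~\ref{thm:torsion}. In Section~\ref{sec:lines} we compute it for lines and prove Theorem~\ref{thm:formula}.

\section{Applications}\label{sec:applications}

\subsection{Symbols}

A discrete valuation on a field $F$, with uniformizer $\varpi$ and residue field $\kappa$, has a residue map $H^r(F)\to H^{r-1}(\kappa)$. If $a$ comes from the valuation ring, this map sends $a$ to $0$ and $(\varpi)a$ to the reduction of $a$; see \cite[Part~I, \S7]{GMS}. For a rational function field $F=F_0(\xi_1,\xi_2,\xi_3)$, the successive residues along $\xi_3=0$, $\xi_2=0$ and $\xi_1=0$ therefore give a map
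\[
\Res\colon H^r(F)\to H^{r-3}(F_0),\qquad \Res\big((\xi_1)(\xi_2)(\xi_3)\,a\big)=\pm a\quad\text{for }a\in H^*(F_0).
\]
Moreover, suppose that each of $u_1,\dots,u_s$ is either one of the $\xi_i$ or a polynomial in them with nonzero constant term. Then $\Res\big((u_1)\cdots(u_s)a\big)=0$ unless all three $\xi_i$ occur among the $u_j$.

\begin{lemma}\label{lem:symbols}
\begin{enumerate}
\item[(a)] If $K'/K$ is finitely generated, then $H^*(K)\to H^*(K')$ is injective for all but finitely many $\ell$.
\item[(b)] If $K_0/\F$ is finitely generated and $u_1,u_2,u_3\in K_0$ are algebraically independent over $\F$, then $(u_1)(u_2)(u_3)\neq0$ in $H^3(K_0)$ for all but finitely many $\ell$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $K'=K(\xi)$ a class $a\in H^*(K)$ is the residue of $(\xi)a$. For a finite extension of degree prime to $\ell$ use corestriction. This proves (a). The class in (b) is detected by $\Res$ over $\F(u_1,u_2,u_3)$, so (b) follows from (a).
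\end{proof}

\subsection{Generic diagrams}

Let $\Pol_d$ be the space of polynomials in $t$ of degree at most $d$, where $d\geq6$. Let $X_d$ be the $\F$-variety of tuples $(s_1,t_1,s_2,t_2,s_3,t_3,x,y)$ consisting of six distinct points of $\A^1$ and of $x,y\in\Pol_d$ with $x(s_i)=x(t_i)$ and $y(s_i)=y(t_i)$. It is a vector bundle over the configuration space of six points. Hence it is irreducible, of dimension $6+2(d-2)=\dim\Pol_d^2$.

\begin{lemma}\label{lem:diagrams}
The projection $X_d\to\Pol_d^2$ is dominant. At the generic point of $X_d$ the following hold.
\begin{enumerate}
\item[(a)] After a finite field extension, $(x,y)$ is a diagram.
\item[(b)] The cross-ratios $c_{12},c_{23},c_{31}$ are algebraically independent over $\F$.
\item[(c)] For each $j\geq4$ the heights $\eta_1,\eta_2,\eta_3,\eta_j$ are independent linear forms in $z\in\Pol_d$.
\end{enumerate}
\end{lemma}
\begin{proof}
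We use the following form of interpolation. If $Q$ has degree $8$, then reduction modulo $Q$ is surjective on $\Pol_d$ for $d\geq7$. For $d=6$ its image is the hyperplane defined by the vanishing of the sum of the residues of $f\,dt/Q$. Put $Q_i=(t-s_i)(t-t_i)$. If $s_i,t_i$ are simple roots of $Q$, then $f(s_i)$ and $f(t_i)$ enter this sum with opposite coefficients exactly when
\begin{equation}\label{eq:opposite}
(Q/Q_i)(s_i)=(Q/Q_i)(t_i).
\end{equation}

First take $Q=Q_1^2Q_2Q_3$. For six generic points \eqref{eq:opposite} fails for $i=3$. So the five linear forms $f(t_i)-f(s_i)$ for $i\leq3$, $f'(s_1)$ and $f'(t_1)$ are independent on $\Pol_d$. At the generic point of $X_d$ the branches at $s_1$ and $t_1$ are therefore transverse, and likewise for the other two pairs. This point is thus isolated in its fibre over $\Pol_d^2$, and the projection is dominant by the dimension count.

For (a) it now suffices to consider a generic pair in $\Pol_d^2$. Ramification at a given point is a condition of codimension $2$. A non-transverse double point at two given points has codimension $3$, and a triple point at three given points has codimension $4$. In each case the codimension exceeds the number of points, so none of these occurs generically.

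For (b), consider the local ring of $\A^6$ along the linear subspace $s_2-t_1=s_3-t_2=s_1-t_3=0$. In this ring $c_{12}^{-1},c_{23}^{-1},c_{31}^{-1}$ are unit multiples of the three defining equations. They form a regular system of parameters, so they are algebraically independent over $\F$.

For (c) take $Q=Q_1Q_2Q_3Q_j$. A linear relation would force $d=6$ and \eqref{eq:opposite} for $i=1,2,3$. These are three homogeneous linear equations for the nonzero vector $Q_j\in\Pol_2$, with coefficients polynomial in the six points. For $t_1=t_2=t_3=0$ and distinct nonzero $s_1,s_2,s_3$, they specialise to $Q_j(s_1)=Q_j(s_2)=Q_j(s_3)=0$. Their determinant is therefore generically nonzero, a contradiction.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:generic}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $u_1,u_2,u_3,\xi_1,\xi_2,\xi_3\in\Bbbk$ algebraically independent over $\F$. By Lemma~\ref{lem:diagrams}, a dense open subset of $X_d$ consists of diagrams and is mapped dominantly to $\A^3$ by the three cross-ratios. So there is a diagram over a finite extension $K_0\subset\Bbbk$ of $\F(u_1,u_2,u_3)$ with $(c_{12},c_{23},c_{31})=(u_1,u_2,u_3)$. Let $C_m$ be a line over this diagram, defined over $K=K_0(\xi_1,\xi_2,\xi_3)$, with heights
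\[
(\eta_1,\dots,\eta_n)=(\xi_1^m,\xi_2,\xi_3,1,\dots,1).
\]
By Theorem~\ref{thm:formula},
\begin{equation}\label{eq:residue}
\Res\theta_\ell(C_m)=\pm2m\,(u_1)(u_2)(u_3)\in H^3(K_0).
\end{equation}

Suppose that $C_m\times\A^r$ and $C_{m'}\times\A^r$ are equivalent over $\Bbbk$, with $m\neq m'$. The equivalence is defined over a finitely generated extension $K'$ of $K$. Choose $\ell>m+m'$ so large that both parts of Lemma~\ref{lem:symbols} apply. By Theorem~\ref{thm:torsion} we have $\theta_\ell(C_m)=\theta_\ell(C_{m'})$ over $K'$, hence over $K$. This contradicts \eqref{eq:residue}.

Suppose next that $C_m\times\A^r$ lies on a hypersurface isomorphic to $\A^{r+2}$. The hypersurface and the isomorphism are again defined over some finitely generated $K'$. Then $\theta_\ell(C_m)=0$ for all large $\ell$, which also contradicts \eqref{eq:residue}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
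Let $K_0$ be generated over $\F$ by the coefficients of $x,y$ and by the parameters of their double points. The generic point of $\Pol_d^2$ lifts to that of $X_d$, so we can number the double points in such a way that Lemma~\ref{lem:diagrams}(a)--(c) hold. The heights are nonzero linear forms over $K_0$ in the coefficients of $z$. Hence $(x,y,z)$ is a closed embedding; call its image $C$.

Complete $\eta_1,\eta_2,\eta_3$ to a basis of the space of these linear forms, and let $F_0$ be generated over $K_0$ by the remaining basis elements. Then $C$ is defined over $K=F_0(\eta_1,\eta_2,\eta_3)$. By (c), each $\eta_j$ with $j\geq4$ is a polynomial in $\eta_1,\eta_2,\eta_3$ over $F_0$ with nonzero constant term. Theorem~\ref{thm:formula} gives
\[
\Res\theta_\ell(C)=\pm2\,(c_{12})(c_{23})(c_{31})\in H^3(F_0),
\]
which is nonzero for large $\ell$ by (b) and Lemma~\ref{lem:symbols}. We conclude as in the previous proof.
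\end{proof}

\subsection{Open problems}\label{sec:open}

A field of transcendence degree at most five over $\F$ has $H^6=0$, so $\theta_\ell$ says nothing about lines defined over it.

\begin{question}
Does $\A^3$ contain a non-rectifiable line over the algebraic closure of $\F_p(u)$?
\end{question}

\begin{question}
Is the generic line of degree five rectifiable over an algebraically closed field?
\end{question}

\section{Twisted torsion}\label{sec:torsion}

We work in the derived $\infty$-categories of \'etale sheaves. Besides purity for smooth pairs, Gysin maps and the K\"unneth formula, we use two standard facts about sheaves of $\Lambda$-modules.
\begin{itemize}
\item \emph{Finiteness} \cite[Th.\ finitude]{SGA4half}: for a variety $\pi\colon Y\to\Spec K$, the functor $R\pi_*$ preserves bounded constructible complexes and commutes with field extensions.
\item \emph{Homotopy invariance} \cite[Exp.~XV]{SGA4}: for the projection $q\colon Y\times\A^1\to Y$, the map $F\to Rq_*q^*F$ is an equivalence.
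\end{itemize}

\subsection{Twists}\label{sec:twists}

Let $A$ be the simplicial $\Lambda$-vector space corresponding to the complex $\Lambda[2]$, and consider the simplicial commutative ring
\[
R=\Sym(A)/\Sym^{\geq4}(A).
\]
As $6$ is invertible in $\Lambda$, we have $\Sym^i(A)\simeq\Lambda[2i]$ for $i\leq3$. Thus, for a scheme $X$,
\[
H^0(X,R)=\bigoplus_{i=0}^3H^{2i}(X)\,\varepsilon^i,\qquad\varepsilon^4=0,
\]
where $\varepsilon$ records the symmetric degree. Multiplication by $2$ on $A$ induces an automorphism $\sigma$ of $R$ with $\sigma(\varepsilon)=2\varepsilon$. The truncated exponential
\[
\exp\colon A\to R^\times,\qquad a\mapsto1+a+a^2/2+a^3/6,
\]
is a homomorphism of simplicial abelian groups.

A \emph{twist} $h$ on $X$ is an $A$-torsor, or equivalently a map $\Lambda\to\Lambda[3]$ of complexes of sheaves. Twists are classified by $H^3(X)$, and two trivialisations of a twist differ by a class in $H^2(X)$. For $Z\subset X$ closed, twists with a trivialisation over $X\setminus Z$ are classified by $H^3_Z(X)$. Changing this trivialisation by $\gamma\in H^2(X\setminus Z)$ adds the coboundary $\partial\gamma$.

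Using $\exp$ we associate with $h$ a sheaf $L_h$ of $R$-modules, locally free of rank one. A trivialisation of $h$ identifies $L_h$ with $R$, and changing it by $\gamma$ multiplies this identification by $\exp(\gamma\varepsilon)$. Since $\exp(a)$ is $1$ modulo the augmentation ideal, there is a canonical equivalence $L_h\otimes_R\Lambda\simeq\Lambda$. The powers of that ideal give a finite filtration of $L_h$ with quotients $\Lambda[2i]$.

\subsection{Determinants}

For a commutative ring, the graded determinant is a natural map from the connective $K$-theory spectrum to the spectrum of graded lines \cite[Cor.~12.17]{BS}. It extends naturally to simplicial commutative rings, because their connective $K$-theory is left Kan extended from smooth rings \cite[App.~A]{EHKSY}; compare \cite[\S3.1]{STV}.

Call a sheaf of $R$-modules on $\Spec K$ \emph{perfect} if it is \'etale locally constant with perfect value. Applying the determinant locally assigns to a perfect $M$ a graded line $\det M$ over $R$ on $\Spec K$. The automorphisms of such a line, up to homotopy, form the group $H^0(K,R)^\times$. As the determinant factors through $K$-theory, it has the usual properties.
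\begin{enumerate}
\item[(D1)] The line $\det0$ is canonically trivial. A finite filtration of $M$ gives an isomorphism $\det M\cong\bigotimes_a\det\mathrm{gr}_aM$. This is natural for equivalences of filtered objects, and is compatible with refining the filtration and with exchanging the summands of a direct sum.
\item[(D2)] The determinant commutes with field extensions, and with base change along $\sigma$ and along $R\to\Lambda$.
\item[(D3)] The automorphism of $R^n[r]$ given by a matrix $\mathsf{B}$ over $H^0(K,R)$ has determinant $(\det\mathsf{B})^{(-1)^r}$.
\end{enumerate}

\subsection{The torsion of an acyclic pair}

Let $\pi\colon Y\to\Spec K$ be a variety, let $C\subset Y$ be closed, and put $U=Y\setminus C$. For a sheaf $F$ defined on a locally closed subset $S\subset U$, let $F_S$ be its extension by zero from $S$ to $Y$, and put
\[
\Gamma_S(F)=R\pi_*F_S .
\]
By finiteness, $\Gamma_S(R)=\Gamma_S(\Lambda)\otimes R$ is perfect. We call $(Y,C)$ \emph{acyclic} if $\Gamma_U(\Lambda)=0$. In that case $\Gamma_U(L_h)=0$ for every twist $h$ on $U$, by the filtration of Section~\ref{sec:twists}.

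A \emph{stratification} of $U$ is a finite chain of closed subsets from $U$ to $\emptyset$. Its successive differences $S_a$ are the \emph{strata}, and it filters $\Gamma_U(F)$ with quotients $\Gamma_{S_a}(F)$. A twist is \emph{admissible} if it is trivial on each stratum of some stratification.

Let $(Y,C)$ be acyclic and $h$ admissible. Choose such a stratification, and a trivialisation of $h$ on each stratum. We obtain an automorphism $\tau$ of the trivial line $\mathbf{1}$:
\begin{equation}\label{eq:tau}
\mathbf{1}=\det\Gamma_U(L_h)\cong\bigotimes_a\det\Gamma_{S_a}(L_h)\cong\bigotimes_a\det\Gamma_{S_a}(R)\cong\det\Gamma_U(R)=\mathbf{1}.
\end{equation}
Base change to $\Lambda$ shows that $\tau\in H^0(K,R)^\times$ is $1$ modulo $\varepsilon$. Define
\[
\theta(Y,C,h)=\text{the coefficient of $\varepsilon^3$ in }\log\tau\ \in H^6(K).
\]

\begin{prop}\label{prop:independent}
The class $\theta(Y,C,h)$ depends only on $(Y,C)$ and on the class of $h$ in $H^3(U)$.
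\end{prop}
\begin{proof}
Changing the trivialisation on a stratum $S$ by $\gamma\in H^2(S)$ multiplies $\tau$ by the determinant $\Delta(\gamma)$ of the automorphism $\exp(\gamma\varepsilon)$ of $\Gamma_S(\Lambda)\otimes R$. The automorphism $\exp(2\gamma\varepsilon)$ is both the square of this one and its base change along $\sigma$. Hence
\[
\Delta(\gamma)^2=\sigma\big(\Delta(\gamma)\big).
\]
Writing $\log\Delta(\gamma)=\sum_{i=1}^3\lambda_i\varepsilon^i$, we get $2\lambda_i=2^i\lambda_i$. So $\lambda_3=0$, and $\theta$ is unchanged.

If we refine the stratification and restrict the trivialisations, then $\tau$ is unchanged by (D1). Two stratifications with strata $S_a$ and $T_b$ both have refinements with strata $S_a\cap T_b$, taken in the two lexicographic orders. One passes from one order to the other by exchanging adjacent strata $S_a\cap T_b$ and $S_{a'}\cap T_{b'}$ with $a<a'$ and $b>b'$. Two such strata are open and closed in their union, so the corresponding subquotient is a direct sum and (D1) applies again.

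Finally, an isomorphism of twists carries trivialisations to trivialisations and preserves \eqref{eq:tau}.
\end{proof}

\subsection{The meridian class}

Let $C\subset\A^N_K$ be a closed subvariety isomorphic to $\A^{N-2}_K$, with complement $U$. The pair $(\A^N,C)$ is acyclic by homotopy invariance. Purity gives an exact sequence
\[
H^3(K)\longrightarrow H^3(U)\xrightarrow{\ \res\ }H^4_C(\A^N)=\Lambda .
\]

\begin{lemma}\label{lem:meridian}
There is a unique admissible class $h_C\in H^3(U)$ with $\res h_C=1$. If $f,g$ generate the ideal of $C$, then $h_C$ vanishes on $\{f\neq0\}$ and on $\{g\neq0\}$.
\end{lemma}
\begin{proof}
Two such classes differ by an element of $H^3(K)$. An admissible class vanishes at every $K$-point of $U$, and such points exist because $K$ is infinite. This proves uniqueness.

The ideal $\mathcal{I}$ of $C$ has two generators, by Serre's argument. Namely, $\mathrm{Ext}^1(\mathcal{I},\mathcal{O})$ is a line bundle on $C$, hence trivial. A generator defines an extension of $\mathcal{I}$ by $\mathcal{O}$ which is projective of rank two, hence free by the Quillen--Suslin theorem.

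For any two generators $f,g$, consider the Mayer--Vietoris coboundary of $(f)(g)$ for the cover $U=\{f\neq0\}\cup\{g\neq0\}$. It vanishes on both open sets, so it is admissible. It is the pullback of the standard generator of $H^3(\A^2_\F\setminus0)$ under the map $(f,g)$, which is smooth along $C$. Its residue is therefore $\pm1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torsion}]
Put $\theta_\ell(C)=\theta(\A^N,C,h_C)$. By uniqueness, $h_C$ is compatible with automorphisms of $\A^N$, with field extensions, and with pullback along $\A^{N+1}\to\A^N$. Part (I) follows from Proposition~\ref{prop:independent}, finiteness and (D2). For (II), pull back a stratification and its trivialisations; by homotopy invariance this does not change \eqref{eq:tau}.

For (III), let $C\subset\Pi\cong\A^{N-1}$. Then $\Pi$ is defined by a polynomial $g$, and $C$ is defined in $\Pi$ by the restriction of a polynomial $f$. By Lemma~\ref{lem:meridian}, the class $h_C$ vanishes on the two strata $\A^N\setminus\Pi$ and $\Pi\setminus C$. Since $(\A^N,\Pi)$ and $(\Pi,C)$ are acyclic, all complexes in \eqref{eq:tau} are zero for this stratification. Hence $\tau=1$.
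\end{proof}

\section{Knotted lines}\label{sec:lines}

Fix a diagram $\nu$ over $K_0$ and a line $C\subset\A^3_K$ over it, as in Theorem~\ref{thm:formula}. Let $q\colon\A^3\to\A^2$ be the projection, and let $w$ be the third coordinate. Let $D=\{G=0\}$ be the reduced image of $\nu$, and $W=\A^2\setminus D$. We stratify $U=\A^3\setminus C$ by the closed subsets $U\supset Z\supset E$, where
\[
Z=q^{-1}(D)\setminus C,\qquad E=\coprod_iE_i,\qquad E_i=q^{-1}(P_i)\setminus C.
\]
The strata are $V=q^{-1}(W)$, $Z^\circ=Z\setminus E$ and $E$. Each $E_i$ is a vertical line with the two points $z(s_i)$ and $z(t_i)$ removed. All signs $\pm$ in this section depend only on conventions, and in particular not on the indices of the double points.

\subsection{The twist near a double point}

The map $(t,w)\mapsto(\nu(t),w)$ restricts to a finite map from an open subset of the $(t,w)$-plane to $U$, with image $Z$. The function $w-z(t)$ is a unit on this open subset. Let
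\[
\tilde h\in H^3_Z(U)
\]
be the Gysin image of its Kummer class. We regard $\tilde h$ as a twist $h$ together with a trivialisation over $V$.

Away from $q^{-1}\{P_1,\dots,P_n\}$, the surface $q^{-1}(D)$ is a smooth divisor with trivial normal bundle, on which $w-z(t)$ vanishes simply along $C$. Hence $h$ is trivial on $Z^\circ$ by the self-intersection formula, and $\res h=\pm1$. We fix the sign of the Gysin map so that $\res h=1$.

We compare this with a \emph{standard model} defined over $\F$. In $\A^3_\F$, with coordinates $(v_1,v_2,u)$, take the pair of skew lines
\[
C^\st=\{v_1=u=0\}\cup\{v_2=u-1=0\}
\]
over the cross $D^\st=\{v_1v_2=0\}$, and define the strata as above. Let $\tilde h^\st$ be the sum of the Gysin images of $(u)$ from $\{v_1=0\}$ and of $(u-1)$ from $\{v_2=0\}$. The stratum $E^\st$ is a curve over $\F$, so $H^3(E^\st)=0$. We fix once and for all a trivialisation of $h^\st$ on $E^\st$.

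In the henselisation of $\A^2_{K_0}$ at $P_i$ write $G=v_1v_2$, where $v_1=0$ and $v_2=0$ are the branches through $s_i$ and $t_i$ respectively. Then $v_1,v_2$ are \'etale coordinates, and they do not depend on $z$. Let $B$ be the henselisation of $\A^2_K$ at $P_i$. Extend the restrictions of $z$ to the two branches to functions $\alpha_1,\alpha_2$ on $B$. The difference $\eta=\alpha_2-\alpha_1$ is a unit with value $\eta_i$ at $P_i$, so $(\eta)=(\eta_i)$ in $H^1(B)$. Define
\[
\varphi\colon B\times\A^1\to\A^3_\F,\qquad\varphi=\big(v_1,\,v_2,\,(w-\alpha_1)/\eta\big).
\]
This map is an isomorphism on vertical lines. It pulls $C^\st$ and its strata back to $C$ and its strata.

\begin{lemma}\label{lem:local}
Over $B$ there is an isomorphism of twists $h\simeq\varphi^*h^\st$, under which the two trivialisations over $V$ differ by $\pm(\eta_i)(G)$.
\end{lemma}
\begin{proof}
On the sheet $v_1=0$ we have $w-z=\eta u$, and on the sheet $v_2=0$ we have $w-z=\eta(u-1)$. By the projection formula,
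\[
\tilde h-\varphi^*\tilde h^\st=\pm(\eta_i)\big(\cl\{v_1=0\}+\cl\{v_2=0\}\big)=\pm\partial\big((\eta_i)(G)\big)
\]
in cohomology with supports in $Z$. The claim follows from Section~\ref{sec:twists}.
\end{proof}

We trivialise $h$ on $E_i$ by pulling back the fixed trivialisation on $E^\st$ through this isomorphism. In particular $h$ is admissible, so it represents $h_C$. On $Z^\circ$ we choose any trivialisation.

\subsection{The connecting map}

We now push the three strata forward to the plane.

\begin{lemma}\label{lem:push}
We have
\[
Rq_*\Lambda_V=\Lambda_W,\qquad Rq_*\Lambda_{Z^\circ}=0,\qquad Rq_*\Lambda_{E_i}=\Lambda_{P_i}[-1],
\]
and likewise in the standard model.
\end{lemma}
\begin{proof}
The first equality is homotopy invariance. For the second, let $D^\circ$ be the smooth part of $D$, and $C^\circ=C\cap q^{-1}(D^\circ)$. There is an exact sequence
\[
0\to\Lambda_{Z^\circ}\to q^*\Lambda_{D^\circ}\to\Lambda_{C^\circ}\to0 .
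\]
Since $C$ is finite over $\A^2$ and $C^\circ\cong D^\circ$, the surjection becomes an equivalence after applying $Rq_*$. The third equality is the cohomology of a line relative to two rational points. A generator is fixed by their order $z(s_i),z(t_i)$.
\end{proof}

With our trivialisations, the filtration of $(L_h)_U$ therefore gives a cofibre sequence
\begin{equation}\label{eq:cofibre}
R_W\longrightarrow Rq_*(L_h)_U\longrightarrow\bigoplus_iR_{P_i}[-1].
\end{equation}
Its connecting map consists of one class for each double point,
\[
\beta_i\in\mathrm{Hom}(R_{P_i}[-2],R_W)=H^2_{P_i}(\A^2_K,R_W).
\]
The trivial twist gives in the same way classes $e_i\in H^2_{P_i}(\A^2_K,\Lambda_W)$, and the standard model gives classes $\beta^\st$ and $e^\st$. Base change to $\Lambda$ shows that $\beta^\st\equiv e^\st$ modulo $\varepsilon$. Let
\[
b_i\in H^2_{P_i}(\A^2_{K_0},R_W)
\]
be the pullback of $\beta^\st$ under $(v_1,v_2)$. \emph{This class is defined over $K_0$ and does not depend on $z$.} Note that $H^*(W)$ acts on the sheaves $\Lambda_W$ and $R_W$, hence on their local and global cohomology.

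\begin{lemma}\label{lem:beta}
The class $e_i$ is the pullback of $e^\st$ under $(v_1,v_2)$, so it is defined over $K_0$ and $b_i\equiv e_i$ modulo $\varepsilon$. Moreover,
\[
\beta_i=b_i\pm\varepsilon\,(\eta_i)(G)\,b_i .
\]
\end{lemma}
\begin{proof}
By excision we may work over $B$. The map $\varphi$ and Lemma~\ref{lem:local} identify \eqref{eq:cofibre} with the pullback of the sequence for the standard model; the base change map is an equivalence on each graded piece by Lemma~\ref{lem:push}. This identification is the identity on the right-hand term, by our choice of trivialisation on $E_i$. On the left-hand term it is multiplication by $\exp(\pm\varepsilon(\eta_i)(G))=1\pm\varepsilon(\eta_i)(G)$. For the trivial twist it is the identity on both terms.
\end{proof}

We use the same letters for the images of these classes in global cohomology. Since $(\A^3,C)$ is acyclic, the $e_i$ define an equivalence from $\Lambda^n[-2]$ to the direct image of $\Lambda_W$ on $\Spec K$. This can be checked on geometric stalks, so it also holds over $K_0$. Thus $H^*(\A^2_{K_0},\Lambda_W)$ is free over $H^*(K_0)$ with basis $e_1,\dots,e_n$, and similarly over $K$ and with coefficients in $R$.

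\subsection{Cross-ratios}

Write $(G)\,e_i=\sum_jg_{ji}\,e_j$ with $g_{ji}\in H^1(K_0)$.

\begin{lemma}\label{lem:cross}
For $j\neq i$ we have $g_{ji}=\pm(c_{ij})$.
\end{lemma}
\begin{proof}
Consider the exact sequences
\[
0\to\Lambda_W\to\Lambda\to\Lambda_D\to0,\qquad 0\to\Lambda_D\to\nu_*\Lambda\to\bigoplus_j\Lambda_{P_j}\to0,
\]
where the last map takes the difference of the values at $t_j$ and $s_j$. Denote the connecting map of the first by $\partial_D$, and the components of that of the second by $\delta_j$.

\emph{Step 1: the standard model.} Here $\Lambda_W=J\boxtimes J$, where $J=\jmath_!\Lambda$ for $\jmath\colon\Gm\to\A^1$. The local cohomology of $J$ at the origin is the stalk of $R\jmath_*\Lambda$, shifted by one, as a module over $H^*(\Gm)$. So it has a basis $\omega\in H^1_0$ and $(v)\omega\in H^2_0$, where $v$ is the coordinate. The class $\omega$ is the coboundary of $1$ for $0\to J\to\Lambda\to\Lambda_0\to0$, and $(v)\omega$ maps to $\pm\cl(0)\in H^2_0(\A^1,\Lambda)$.

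The sequence $0\to J\boxtimes J\to J\boxtimes\Lambda\to J\boxtimes\Lambda_0\to0$ maps to the first sequence above. Hence for $\mu\in H^*_0(\A^1,J)$ we have
\begin{equation}\label{eq:kunneth}
\mu\times\omega=\pm\partial_D(\mu),
\end{equation}
where on the right $\mu$ is viewed as a class on $D^\st$ carried by the branch $v_2=0$. In particular $\omega\times\omega=\pm\partial_D\delta(1)$. This class spans $H^2_0(\A^2,\Lambda_W)$, so $e^\st$ is a nonzero multiple of it. A common rescaling of all the $e_i$ does not affect the $g_{ji}$, so we may assume $e^\st=\partial_D\delta(1)$. Now
\[
(v_1v_2)(\omega\times\omega)=\big((v_1)\omega\big)\times\omega-\omega\times\big((v_2)\omega\big).
\]
By \eqref{eq:kunneth}, the two terms are, up to sign, the images under $\partial_D$ of the classes of the origin on the two branches. Exchanging $v_1$ and $v_2$ changes the sign of the left-hand side and exchanges the branches. So these two classes occur with opposite signs.

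\emph{Step 2: the global class.} Pulling back by $(v_1,v_2)$ gives $e_j=\partial_D\delta_j(1)$ for all $j$, and
\[
(G)\,e_i=\pm\partial_D(y_i)
\]
for a class $y_i\in H^2_{P_i}(D)$ with $\nu^*y_i=\cl(s_i)-\cl(t_i)$. This condition determines $y_i$ up to $\delta_iH^1(K_0)$, an ambiguity which affects only $g_{ii}$. We may therefore take for $y_i$ the class of the Cartier divisor on $D$ which is supported at $P_i$ and has there the local equation
\[
f_i=(t-s_i)/(t-t_i).
\]
Its image in $H^2(D)$ is the first Chern class of the associated line bundle $\mathcal{L}$.

The exact sequence $1\to\Gm\to\nu_*\Gm\to\bigoplus_j(\Gm)_{P_j}\to1$ on $D$ describes $\mathcal{L}$ by gluing constants, one at each double point. The bundle $\nu^*\mathcal{L}$ is generated by $f_i^{-1}$, whereas near $P_j$, for $j\neq i$, the bundle $\mathcal{L}$ is generated by $1$. So the gluing constant at $P_j$ is
\[
\big(f_i(s_j)/f_i(t_j)\big)^{\pm1}=c_{ij}^{\pm1}.
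\]
By the Kummer sequence, $c_1(\mathcal{L})\equiv\pm\sum_{j\neq i}\delta_j(c_{ij})$ modulo $\delta_iH^1(K_0)$. Applying $\partial_D$ proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:formula}}

Let $\mathsf{B}$ be the matrix over $H^0(K,R)$ whose $i$-th column expresses $\beta_i$ in the basis $e_1,\dots,e_n$. The two acyclic filtered complexes in \eqref{eq:tau} have the same graded pieces, and the piece belonging to $Z^\circ$ is zero. Their connecting maps are $(\beta_i)$ and $(e_i)$. So the automorphism $\mathsf{B}$ of $\Gamma_V(R)\simeq R^n[-2]$ and the identity of $\Gamma_E(R)$ extend to an equivalence between them. By (D1) and (D3), $\tau=(\det\mathsf{B})^{\pm1}$. Hence
\[
\theta_\ell(C)=\pm\big(\text{the coefficient of $\varepsilon^3$ in }\tr\log\mathsf{B}\big).
\]

By Lemma~\ref{lem:beta}, the entries of $\mathsf{B}$ have the form
\[
\mathsf{B}_{ji}=\mathsf{B}'_{ji}\pm\varepsilon\,(\eta_i)\,\mathsf{B}''_{ji},
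\]
where $\mathsf{B}'$ and $\mathsf{B}''$ are defined over $K_0$ and depend only on the diagram. Modulo $\varepsilon$, the matrix $\mathsf{B}'$ is the identity and $\mathsf{B}''_{ji}=g_{ji}$. Every factor $(\eta_i)$ comes with a factor $\varepsilon$, and $(\eta_i)(\eta_i)=0$. Expanding the logarithm thus gives
\[
\theta_\ell(C)=\sum_{|I|\leq3}(\eta_I)\,a_I,
\]
with classes $a_I\in H^{6-|I|}(K_0)$ that are independent of $K$ and $z$.

In the terms with $|I|=3$ all three powers of $\varepsilon$ accompany heights, so only the reductions of $\mathsf{B}'$ and $\mathsf{B}''$ modulo $\varepsilon$ contribute. These terms add up to $\pm\frac13\tr\mathsf{N}^3$, where $\mathsf{N}_{ji}=(\eta_i)g_{ji}$. A term of this trace with a repeated index vanishes. By Lemma~\ref{lem:cross}, a triple $\{i,j,k\}$ contributes, with a common sign, three copies of each of
\[
(\eta_i)(c_{ij})(\eta_j)(c_{jk})(\eta_k)(c_{ki})
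\qquad\text{and}\qquad
(\eta_i)(c_{ki})(\eta_k)(c_{jk})(\eta_j)(c_{ij}).
\]
These two products differ by two transpositions of classes of degree one, so they are equal. Therefore $a_{\{i,j,k\}}=\pm2\,(c_{ij})(c_{jk})(c_{ki})$. \qed

\end{document}
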